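\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper]{geometry}

\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\e}{\varepsilon}
\newcommand{\F}{\mathcal{F}}
\newcommand{\U}{\mathcal{U}}
\newcommand{\B}{\mathcal{B}}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem{mcor}[mthm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Invariant measures on tropical K3 surfaces]{Invariant measures and orbit closures\\ on tropical K3 surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A tropical Wehler surface is the boundary of a convex polytope of $\R^3$ whose facet normals have entries in $\{-1,0,1\}$. It carries three area preserving, piecewise affine involutions. When all $26$ facets are present, and for an open dense set of coefficients, we show that every orbit of the group they generate is finite or dense, that the area is the only invariant probability measure without atoms, and that the action has a spectral gap. For generic coefficients, the number of finite orbits is finite. For integral coefficients, the points with a given denominator form a bounded number of orbits.
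\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Tropical Wehler surfaces and Vieta involutions}
Set $M=\{-1,0,1\}^3\setminus\{0\}$. To a parameter $c\in\R^M$ we attach the affine functions $\ell_m(x)=c_m+\langle m,x\rangle$ and the compact convex polytope
\[
P=\{x\in\R^3\;;\;\ell_m(x)\geq 0\text{ for all }m\in M\}.
\]
When $P$ has non-empty interior, the sphere $S=\partial P$ is a \textbf{tropical Wehler surface}. For $k=1,2,3$, the function $A_k^\pm(x)=\min\{\ell_m(x)\mp x_k\;;\;m_k=\pm1\}$ does not depend on $x_k$, and the \textbf{Vieta involution} $\sigma_k$ is the map which replaces $x_k$ by
\begin{equation}\label{eq:vieta}
A_k^-(x)-A_k^+(x)-x_k .
\end{equation}
It reflects each chord of $P$ parallel to the basis vector $e_k$ about its midpoint. In this way, the group $\Gamma=\Z/2\Z*\Z/2\Z*\Z/2\Z$ acts on $S$ by piecewise affine homeomorphisms. It preserves the lattice area $\lambda$ (see \S\ref{par:lattice}), which we normalize to be a probability measure.

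This action describes degenerating K3 surfaces. An equation $a_0+\sum_{m\in M}a_mX^m=0$ over a valued field defines a surface of degree $(2,2,2)$ in $(\mathbb P^1)^3$. If $c_m$ is the valuation of $a_m/a_0$, then $S$ is the skeleton of its tropicalization, and the $\sigma_k$ are the tropicalizations of its three involutions \cite[\S2]{Fil}. This interpretation is not used below.

Piecewise affine actions on the skeleta of K3 surfaces were put forward by Kontsevich and Soibelman \cite[\S6.8]{KS}. Filip \cite{Fil} constructed invariant currents and measures for a single hyperbolic automorphism (see also \cite{Iro}), and his simulations on $S$ display elliptic islands inside a chaotic sea. On the complex points of a K3 surface, the dynamics of a large \emph{group} of automorphisms is known to be rigid \cite{Can,CD1,CD2}, and there are similar results on the $p$-adic points of Markov surfaces \cite{CJ}. Here we solve the corresponding problem on the skeleton: \emph{what are the invariant measures and the orbit closures of $\Gamma$ on $S$?} As far as we know, even the existence of a dense orbit had not been established outside the Kummer examples of \cite{Fil}, which are quotients of linear actions on a torus.

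\subsection{Classification}
Set $F_m=P\cap\{\ell_m=0\}$. We say that $P$ is \textbf{full} if each of the $26$ sets $F_m$ is a facet. The corresponding parameters form a non-empty open cone $\F\subset\R^M$. A parameter is \textbf{generic} if its coordinates are linearly independent over $\Q$.

\begin{mthm}\label{thm:main}
There is an open cone $\U\subset\F$, containing every generic parameter of $\F$, such that the following holds for all $c\in\U$.
\begin{enumerate}[\em (1)]
\item The only infinite, closed, $\Gamma$-invariant subset of $S$ is $S$ itself. In particular, every orbit is finite or dense.
\item Every $\Gamma$-invariant ergodic probability measure on $S$ is either the average on a finite orbit or the area $\lambda$, and $\lambda$ is ergodic.
\end{enumerate}
\end{mthm}

\begin{rem}
(1) The cone $\U$ is dense and has full measure in $\F$. Being open, it contains integral parameters, which are the ones coming from surfaces over $\mathbf C(\!(t)\!)$.

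(2) Some hypothesis is needed. The examples of Section~\ref{sec:examples} show that the theorem fails on an open set of parameters outside $\F$, and also for some parameters in $\F\setminus\U$.
\end{rem}

\begin{mthm}\label{thm:gap}
Let $c\in\U$.
\begin{enumerate}[\em (1)]
\item The averages on any sequence of pairwise distinct finite orbits converge to $\lambda$.
\item There exists $\kappa>0$ such that $\max_k\|f\circ\sigma_k-f\|_2\geq\kappa\|f\|_2$ for every $f\in L^2(S,\lambda)$ of mean zero.
\end{enumerate}
\end{mthm}

\subsection{Finite orbits}
The number of finite orbits depends on the arithmetic of $c$. The first statement is a tropical counterpart of the finiteness theorems of \cite{CD2}.

\begin{mthm}\label{thm:finite}
If $c\in\F$ is generic, then $\Gamma$ has only finitely many finite orbits. Thus, all points of $S$ but finitely many have a dense orbit, and there are finitely many ergodic invariant probability measures.
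\end{mthm}

Now suppose that $c$ is integral. The \textbf{denominator} of a point $x\in\Q^3$ is the least $n\geq1$ such that $nx\in\Z^3$. The points of $S$ with denominator $n$ form a finite invariant set $S_n$. The next result may be compared with the transitivity problems for Vieta involutions modulo $p$ studied in \cite{BGS,FLST}.

\begin{mthm}\label{thm:integral}
Let $c\in\U\cap\Z^M$. A point of $S$ has a finite orbit if and only if it is rational. The number of orbits of $\Gamma$ in $S_n$ is bounded independently of $n$.
\end{mthm}

\subsection{Lagrangian tori}
For a generic $c\in\F$, the polytope $P$ is the moment polytope of a closed toric symplectic manifold of dimension $6$. Denote by $L_x$ the Lagrangian torus above an interior point $x$, and set $h=\min_m\ell_m$.

\begin{mcor}\label{cor:toric}
There exists $s_0>0$ such that, for almost every $x$ with $0<h(x)<s_0$, the torus $L_x$ is Hamiltonian isotopic to $L_y$ for a dense set of points $y$ in the sphere $\{h=h(x)\}$.
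\end{mcor}

Density phenomena of this kind go back to Chekanov's classification of product tori in $\mathbf C^n$ \cite{Che}. In closed toric manifolds of dimension $4$, see \cite{Sch} for Hamiltonian classes which are dense along a circle.

\subsection{Comments on the proofs}
The product of two Vieta involutions rotates each of the circles cut on $S$ by a family of parallel planes. Spreading a closed set or a measure along one family of invariant tori, and then along a transverse one, is a method of Goldman \cite{Gol}, Previte and Xia \cite{PX}, Cantat \cite{Can}, and Cantat and Dujardin \cite{CD1}. In particular, the disintegration argument of \S\ref{par:measures} is adapted from \cite[\S4]{CD1}.

On a complex surface, this method rests on analyticity: the rotation vector of a parabolic automorphism is not constant on any open set. This is false on $S$. The rotation number can be equal to $1/2$ or $1/3$ on a whole annulus, and remain so under every perturbation of $c$. Most of our work deals with such annuli. We compute the rotation number in closed form, we list the polygons for which it cannot vary, and we prove that on a full polytope no segment can stay trapped in the corresponding annuli (Proposition~\ref{pro:escape}). An area argument and quantifier elimination then lead from generic parameters to an open set.

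Three further ideas are borrowed. Deducing a spectral gap from the absence of invariant measures on a space of directions goes back to Burger \cite{Bur}; see \cite{DD} for a microlocal version for diffeomorphisms. The commensurability argument of Section~\ref{sec:finite} is analogous to that of Gutkin, Hubert and Schmidt \cite{GHS} for translation surfaces, and the moves of Section~\ref{sec:integral} to those of Hubert and Leli\`evre \cite{HL} for square-tiled surfaces.

We do not treat stationary measures, polytopes which are not full, or higher dimensions.

\subsection{Structure of the paper}
Section~\ref{sec:examples} contains two examples. Section~\ref{sec:twists} describes the product of two involutions, and Section~\ref{sec:full} establishes the key property of full polytopes. Theorems~\ref{thm:main} to~\ref{thm:integral} are proven in Sections~\ref{sec:main} to~\ref{sec:integral}, and Corollary~\ref{cor:toric} in Section~\ref{sec:toric}.

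\section{Two examples}\label{sec:examples}

\subsection{Boxes}
Take $c_{\pm e_k}$ close to $1$ and all other coefficients very large. Then $P$ is a box, the $\sigma_k$ act on it as three commuting reflections, and all orbits have at most $8$ points. These parameters form an open set, disjoint from $\F$.

\subsection{Symmetric polytopes}
Take for $c_m$ the Euclidean norm of $m$. The planes $\{\ell_m=0\}$ touch the unit ball at $26$ distinct points, so $P$ is full. However $A_k^+=A_k^-$, so each $\sigma_k$ is a change of sign, and again all orbits are finite. If we perturb $c$ and keep only the symmetry $m_3\mapsto-m_3$, then $P$ remains full and the function $|x_3|$ remains invariant.

\section{The dynamics of tropical twists}\label{sec:twists}

From now on, \emph{$P$ is full}. We denote by $|\gamma|$ the word length of $\gamma\in\Gamma$. A \textbf{segment} is a line segment contained in $S$ and not reduced to a point; it always lies in a facet.

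\subsection{Lattice length and area}\label{par:lattice}
On a line with rational direction, the lattice length is normalized so that a primitive integral vector has length $1$. On $F_m$, the lattice area is normalized so that $\Z^3\cap m^\perp$ has covolume $1$. By \eqref{eq:vieta}, each element of $\Gamma$ is piecewise affine with linear parts in $\mathsf{GL}_3(\Z)$, so it preserves both. All lengths below are lattice lengths.

\subsection{The rotation number}
Fix $k$, let $i<j$ be the other two indices, and set $T_k=\sigma_i\sigma_j$. We call $x_k$ the \textbf{height}. For $z$ in the interval $I_k=x_k(P)$, the slice $Q_k(z)=P\cap\{x_k=z\}$ is a polygon with non-empty interior in the $(x_i,x_j)$-plane; the two extreme slices are the facets $F_{\pm e_k}$. Its boundary $C_k(z)$ will be called a \textbf{fiber}. Let $w^\pm(z)$ be the length of the image of $Q_k(z)$ under $x_i\pm x_j$.

It is known that $T_k$ rotates each fiber \cite{Nob,Fil}. The variation of the angle is the subject of a question in \cite[\S1.3]{Fil}; here is a formula for it.

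\begin{lem}\label{lem:rotation}
The fiber $C_k(z)$ has length $w^+(z)+w^-(z)$, and $T_k$ acts on it as the rotation of length $w^-(z)$. Its rotation number is therefore
\[
\rho_k(z)=\frac{w^-(z)}{w^+(z)+w^-(z)}.
\]
\end{lem}

\begin{proof}
Write $(x,y)$ for $(x_i,x_j)$. The edges are parallel to $(1,0)$, $(0,1)$ or $(1,\pm1)$, so the length element is $\frac12(|d(x+y)|+|d(x-y)|)$. This gives the total length.

On the edges which are not horizontal, the length element is $|dy|$. Hence $\sigma_i$ is an orientation reversing isometry of the fiber, which fixes the midpoint of the top side (this side may be a vertex). Likewise $\sigma_j$ is an orientation reversing isometry which fixes the midpoint of the right side. Let $t$ and $r$ be the lengths of these two sides, and let $d\geq0$ be the length of the diagonal edge between them. Then $\sigma_i\sigma_j$ is the counterclockwise rotation of length $r+2d+t$. Along these three edges, $x-y$ decreases from its maximum to its minimum, by $r$, $2d$ and $t$ successively. So $r+2d+t=w^-$.
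\end{proof}

\subsection{Bands}\label{par:bands}
The heights of the vertices of $P$ cut $I_k$ into finitely many open intervals $J$. The annuli $B=S\cap\{x_k\in J\}$ are the \textbf{$k$-bands}. The \textbf{list} of $B$ is the set of $m\in M$ such that $F_m$ meets $B$. For every $z\in J$, the elements $m$ of the list correspond bijectively to the edges of $Q_k(z)$. The edge attached to $m$ has inward normal $(m_i,m_j)$ and support number $s_m=c_m+m_kz$, and consecutive edges lie in facets which intersect. Since $x_k$ maps $\Z^3\cap m^\perp$ onto $\Z$ for each $m$ in the list, on $B$ the measure $\lambda$ is a constant multiple of the product of $dz$ with the length on the fibers.

Set $H(n)=-\min_{Q_k(z)}\langle n,\cdot\rangle$, so that
\[
w^+=H(1,1)+H(-1,-1),\qquad w^-=H(1,-1)+H(-1,1).
\]
If a diagonal vector $n=(\pm1,\pm1)$ is the normal attached to $m$, then $H(n)=s_m$. Otherwise $n$ lies strictly between the consecutive normals $n',n''$ attached to some $m',m''$. These are not both diagonal, so they form a basis of $\Z^2$. Thus $n=\alpha n'+\beta n''$ with positive integers $\alpha,\beta$, and $H(n)=\alpha s_{m'}+\beta s_{m''}$. In this way $w^\pm$ are linear forms in the variables $s_m$, with non-negative integral coefficients, and on $J$
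\begin{equation}\label{eq:widths}
w^\pm(z)=a^\pm(c)+b^\pm z,
\end{equation}
where $b^\pm\in\Z$ and $a^\pm$ are non-zero integral linear forms in $c$. We set
\begin{equation}\label{eq:delta}
\Delta_B=b^-a^+-b^+a^-=b^-w^+(z)-b^+w^-(z),
\end{equation}
so that $\rho_k'=\Delta_B/(w^++w^-)^2$ on $J$.

\begin{defi}
The band $B$ is \textbf{twisting} if the number $\Delta_B$ is non-zero. It is \textbf{aperiodic} if it is twisting, or if $\rho_k$ is an irrational constant on $J$. It is \textbf{rigid} if the linear forms $a^+$ and $a^-$ are proportional, and \textbf{flexible} otherwise.
\end{defi}

We call a fiber rational or irrational according to its rotation number. An aperiodic band contains at most countably many rational fibers, while $\rho_k$ is a rational constant on a rigid band.

\begin{lem}\label{lem:generic}
Let $c$ be generic. If a flexible band is not twisting, then $b^+=b^-=0$ and its rotation number is irrational. In particular, flexible bands are aperiodic.
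\end{lem}

\begin{proof}
If $\Delta_B$ vanishes at $c$, it vanishes as a linear form. Since $a^+$ and $a^-$ are linearly independent, $b^+=b^-=0$ and $a^+(c)/a^-(c)\notin\Q$.
\end{proof}

\begin{lem}\label{lem:polygons}
Up to the symmetries of the square, the set of normals $(m_i,m_j)$ of a rigid band is one of the following:
\begin{enumerate}
\item[\em (R)] $(\pm1,0)$ and $(0,\pm1)$;
\item[\em (T)] $(1,1)$, $(0,-1)$ and $(-1,0)$;
\item[\em (Z)] two \textbf{legs} $(\pm1,1)$, a \textbf{base} $(0,-1)$, and possibly a \textbf{cap} $(0,1)$.
\end{enumerate}
\end{lem}

\begin{proof}
In a rigid band, the same variables $s_m$ occur in $w^+$ and $w^-$. If no normal is diagonal, we are in case (R). Otherwise we may assume that $(1,1)$ is a normal. Its variable occurs in $w^+$, hence in $w^-$, and by symmetry we may assume that it occurs in $H(1,-1)$. So $(1,-1)$ lies strictly between $(1,1)$ and the next normal in the clockwise order, which must be $(0,-1)$. The variable of $(0,-1)$ occurs in $w^-$, hence in $H(-1,-1)$. So the next normal is $(-1,1)$ or $(-1,0)$. The first possibility gives case (Z). In the second one, $w^+$ involves only the three normals already found. Any further normal would produce a new variable in $H(-1,1)$, so we are in case (T).
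\end{proof}

\section{Full polytopes and transverse twists}\label{sec:full}

\subsection{Adjacent facets}

\begin{lem}\label{lem:full}
Let $m^1,\dots,m^r$ be $r\geq2$ distinct elements of $M$ whose facets have a common point.
\begin{enumerate}[\em (1)]
\item No element of $M$ is a linear combination of the $m^a$ with positive coefficients.
\item There is an index $l$ such that $m^1_l=m^2_l\neq0$.
\item If $r=3$, the $m^a$ lie in a common face of the cube $[-1,1]^3$.
\end{enumerate}
\end{lem}

\begin{proof}
Suppose that $n=\sum\alpha_am^a$ belongs to $M$, with $\alpha_a>0$. The function $\ell_n-\sum\alpha_a\ell_{m^a}$ is constant, and it is non-negative at the common point. Hence $F_n\subset F_{m^1}\cap F_{m^2}$, and $F_n$ is not a facet. This proves (1).

Opposite facets are disjoint, so $m^1+m^2\neq0$. If (2) failed, $m^1+m^2$ would belong to $M$, contradicting (1).

Suppose that (3) fails. By (2), each of the three pairs agrees in a non-zero coordinate, and these three coordinates are distinct. Up to a symmetry of the cube, the vectors are $(t_1,1,1)$, $(1,t_2,1)$ and $(1,1,t_3)$, with $t_a\in\{0,-1\}$. Then
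\[
\sum_a\frac{m^a}{1-t_a}=\Big(\sum_a\frac1{1-t_a}-1\Big)(1,1,1),
\]
and the factor on the right is at least $1/2$. This contradicts (1).
\end{proof}

\subsection{Rigid bands}
In cases (R) and (T) of Lemma~\ref{lem:polygons}, two consecutive normals never agree in a non-zero coordinate. The same holds for the base and a leg in case (Z). By Lemma~\ref{lem:full}(2), the corresponding elements of $M$ must agree in their $k$-th coordinate. We obtain:

\begin{lem}\label{lem:sign}
For every rigid $k$-band there is a sign $\e=\pm1$ such that $m_k=\e$ for all $m$ in its list, except possibly for the cap. In particular, if an element $m$ of the list satisfies $m_k=0$, then it is the cap, and it has only one non-zero coordinate.
\end{lem}

\begin{lem}\label{lem:two}
Suppose that a rigid $1$-band $B_1$ meets a rigid $2$-band $B_2$. Then both are of type {\em (Z)}, and they have the same legs $(\e_1,\e_2,\pm1)$, for some signs $\e_1,\e_2$. The base of $B_1$ is $(\e_1,-\e_2,0)$ and the base of $B_2$ is $(-\e_1,\e_2,0)$. Moreover, $B_1\cap B_2$ does not meet any rigid $3$-band.
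\end{lem}

\begin{proof}
Pick $x\in B_1\cap B_2$. Both ends of the chord of $P$ through $x$ in the direction $e_3$ lie in $B_1\cap B_2$. So the two lists share an element with $m_3=1$, and also an element with $m_3=-1$.

Let $\e_1$ be the sign of $B_1$. Suppose that $B_1$ is not of type (Z) with legs of the form $(\e_1,a,\pm1)$. Then it is of type (R), of type (T), or of type (Z) with legs of the form $(\e_1,\pm1,a)$. In each of these cases, there is a sign $b$ such that the only element of its list with $m_3=b$ is $(\e_1,0,b)$. This element belongs to the list of $B_2$, in contradiction with the second assertion of Lemma~\ref{lem:sign}.

Thus $B_1$ has legs $(\e_1,a,\pm1)$, and by symmetry $B_2$ has legs $(a',\e_2,\pm1)$. The legs are the only elements of these lists with $m_3\neq0$, so they coincide. This determines the bases. Finally, if $B_1$ also met a rigid $3$-band, its legs would be of the form $(\e_1,\pm1,\e_3)$, which is not the case.
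\end{proof}

\subsection{Separating families of bands}

\begin{defi}
Let $\B$ be a family of bands. A \textbf{$\B$-coordinate} is a function $x_k\circ\gamma$, restricted to $\gamma^{-1}(B)$, where $\gamma\in\Gamma$ and $B\in\B$ is a $k$-band; its length is $|\gamma|$. The family $\B$ is \textbf{$N$-separating} if every segment contains a subsegment on which some $\B$-coordinate of length at most $N$ is defined, affine and non-constant. It is \textbf{separating} if it is $N$-separating for some $N$.
\end{defi}

The next proposition holds for every full polytope, generic or not.

\begin{pro}\label{pro:escape}
The family of flexible bands is separating.
\end{pro}

\begin{proof}
Let $d=\min_m(c_m+c_{-m})>0$, let $D$ be the largest length of the intervals $I_k$, and set $N=4+2\lceil D/d\rceil$. Suppose that a segment $L_0$ violates the definition for this $N$. We shrink $L_0$ so that each $\gamma$ with $|\gamma|\leq N$ is affine on $L_0$, and each $x_k\circ\gamma$ either is constant on $L_0$ or takes its values in the interval of a single band. For an image $L=\gamma(L_0)$ with $|\gamma|\leq N$, let $K(L)$ be the non-empty set of indices $k$ such that $x_k$ is not constant on $L$. By assumption,
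\begin{equation}\label{eq:trapped}
\text{for each $k\in K(L)$, the segment $L$ lies in a rigid $k$-band.}
\end{equation}
By Lemma~\ref{lem:two}, $K(L)$ has one or two elements.

\smallskip
\textbf{Step 1.--} \emph{There is an image $L$, by a word of length at most $1$, such that $K(L)$ has two elements.}

Suppose that $K(L_0)=\{1\}$. Then $L_0$ is parallel to $e_1$, so it lies in a facet with $m_1=0$. By \eqref{eq:trapped} and Lemma~\ref{lem:sign}, this facet is the cap of a rigid $1$-band. Exchanging the indices $2$ and $3$ if necessary, the cap is $(0,a,0)$ and the base is $(\e,-a,0)$. The base is the only element of the list with $m_2=-a$, so $\sigma_2$ maps $L_0$ into the base. On $\sigma_2(L_0)$, the coordinate $x_3$ is constant and $x_1$ is not. The equation of the base shows that $x_2$ is not constant either.

\smallskip
\textbf{Step 2.--} \emph{The segment drifts to infinity.}

We may now assume that $K(L)=\{1,2\}$. Let $(\e_1,\e_2,\pm1)$ be the common legs of the two rigid bands containing $L$. Their bases are the parallel facets $F=F_m$ and $F'=F_{-m}$, where $m=(\e_1,-\e_2,0)$. In the list of the $1$-band, the base is the only element whose second coordinate is $-\e_2$, and all other elements have second coordinate $\e_2$. So $L$ or $\sigma_2(L)$ is contained in $F$. Since $\sigma_2$ preserves $x_1$ and $x_3$, we may assume that $L\subset F$, without changing $K(L)$ or the $1$-band.

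In the list of the $2$-band of $L$, the base is the only element with first coordinate $-\e_1$. Hence $\sigma_1(L)\subset F'$. On this segment $x_3$ is constant and $x_2$ is not, so $K(\sigma_1(L))=\{1,2\}$. It lies in the same $2$-band as $L$. By \eqref{eq:trapped} and Lemma~\ref{lem:two}, its $1$-band has the same legs, and therefore has base $F$. So $\sigma_2\sigma_1(L)\subset F$. For the same reasons, this new segment satisfies $K=\{1,2\}$, with the same legs, and we can repeat the argument.

Comparing the equations of $F$ and $F'$, we see that each application of $\sigma_2\sigma_1$ increases $\e_1x_1$ by $c_m+c_{-m}\geq d$. After $\lceil D/d\rceil+1$ applications, $x_1$ has left $I_1$. All the words used have length at most $N$, so this is a contradiction.
\end{proof}

We shall mostly use the separation property in the following form.

\begin{lem}\label{lem:cells}
If $\B$ is separating, then $S$ can be partitioned into finitely many relatively open convex polyhedra, called \textbf{cells}, with the following property. For each cell, there are finitely many $\B$-coordinates $x_k\circ\gamma$ which are defined on the cell and jointly injective on it, each $\gamma$ being affine on the cell. If $c$ is integral, the cells may be chosen rational.
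\end{lem}

\begin{proof}
Suppose that $\B$ is $N$-separating. Choose the cells so that, on each of them, every $\gamma$ with $|\gamma|\leq N$ is affine, and every $x_k\circ\gamma$ either takes its values in the interval of one band or is equal to the height of a vertex. If the $\B$-coordinates of length at most $N$ which are defined on a cell were not jointly injective, they would all be constant on a segment in this cell. This contradicts the definition.
\end{proof}

On a cell of dimension $2$, two of these coordinates have linearly independent differentials; we say that they are \textbf{independent}.

\section{Proof of Theorem~\ref{thm:main}}\label{sec:main}

In \S\S\ref{par:closed} and~\ref{par:measures}, we assume that \emph{the aperiodic bands are separating}, and we use the corresponding cells. By Lemma~\ref{lem:generic} and Proposition~\ref{pro:escape}, this assumption holds when $c$ is generic.

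\subsection{Closed invariant subsets}\label{par:closed}

\begin{pro}\label{pro:closed}
Every infinite, closed, $\Gamma$-invariant subset $Z\subset S$ is equal to $S$.
\end{pro}

\begin{proof}
Some cell contains infinitely many points of $Z$. So $Z$ meets infinitely many fibers of some aperiodic $k$-band. If one of them is irrational, it is contained in $Z$. Otherwise the band is twisting, the rotation numbers of these fibers are distinct rational numbers in $[0,1]$, and their denominators are unbounded. Then $Z$ contains finer and finer subsets of a sequence of fibers, so it contains a limit fiber. In both cases, $Z$ contains a segment.

By separation, $Z$ meets all the fibers of some aperiodic band whose heights lie in a certain interval. It contains those which are irrational, and hence all of them. Thus $Z$ has non-empty interior.

We have shown that a closed invariant subset with empty interior is finite. This applies to the boundary $\partial Z$. The complement of a finite set in a sphere is connected, and $Z\setminus\partial Z$ is a non-empty open and closed subset of $S\setminus\partial Z$. Hence $Z=S$.
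\end{proof}

\subsection{Invariant measures}\label{par:measures}

\begin{pro}\label{pro:measures}
The area $\lambda$ is the only $\Gamma$-invariant probability measure without atoms.
\end{pro}

\begin{proof}
Let $\mu$ be a non-zero, finite, invariant measure without atoms. Denote by $\eta_{k,z}$ the normalized length on $C_k(z)$. An irrational rotation is uniquely ergodic. So, disintegrating $\mu$ with respect to $x_k$, we see that its conditional measure on almost every irrational fiber $C_k(z)$ is $\eta_{k,z}$.

\smallskip
\textbf{Step 1.--} \emph{For some $k$ and some non-zero measure $\nu$ on $I_k$, we have $\mu\geq\int\eta_{k,z}\,d\nu(z)$.}

Choose a cell of positive mass. Its coordinates are jointly injective, and each of them has only countably many values which correspond to rational fibers. So, outside a countable set, every point of the cell has an image on an irrational fiber. Since $\mu$ is invariant and has no atom, it gives positive mass to the union of the irrational fibers $C_k(z)$, for some $k$.

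\smallskip
\textbf{Step 2.--} \emph{The measure $\mu$ is absolutely continuous with respect to $\lambda$.}

Consider a coordinate $\varphi=x_l\circ\gamma$ attached to an aperiodic band $B$. Let $E_z$ be the set of points of $C_k(z)$ near which the restriction of $\varphi$ to this fiber is defined, affine and non-constant. By separation, we can choose $\varphi$ so that $E_z\neq\emptyset$ for a set of heights $z$ of positive $\nu$-measure. Then
\[
\nu'=\int\varphi_*\big(\eta_{k,z}|_{E_z}\big)\,d\nu(z)
\]
is a non-zero absolutely continuous measure on $I_l$. By invariance, $\nu'\leq(x_l)_*(\mu|_B)$. Since $\nu'$-almost every fiber of $B$ is irrational, we get $\mu\geq\int\eta_{l,z}\,d\nu'(z)$. The right hand side is absolutely continuous with respect to $\lambda$ (see \S\ref{par:bands}).

So the absolutely continuous part of $\mu$ is non-zero. The singular part of $\mu$ is also invariant and has no atom. If it were non-zero, the same conclusion would apply to it, which is absurd.

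\smallskip
\textbf{Step 3.--} \emph{The density $f$ of $\mu$ is constant.}

On an aperiodic $k$-band, $f$ coincides almost everywhere with a function of $x_k$. On a cell of dimension $2$, it is therefore a function of each of two independent coordinates, so it is almost everywhere constant. Let $Z$ be the set of points having no neighborhood on which $f$ is almost everywhere constant. This set is closed, invariant, and disjoint from the cells of dimension $2$. By Proposition~\ref{pro:closed} it is finite. Thus $S\setminus Z$ is connected and $f$ is constant.
\end{proof}

It follows that $\lambda$ is ergodic. An ergodic probability measure with an atom is the average on a finite orbit. So both assertions of Theorem~\ref{thm:main} hold as soon as the aperiodic bands are separating.

\subsection{Twisting bands}
An irrational constant rotation number does not survive a perturbation of $c$. To obtain an open set of parameters, we must rely on the twisting bands only. The coordinates attached to this family will be called \textbf{twisting coordinates}.

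\begin{pro}\label{pro:twisting}
If $c\in\F$ is generic, the twisting bands are separating.
\end{pro}

\begin{proof}
Note that Proposition~\ref{pro:closed} applies to $c$.

\smallskip
\textbf{Step 1.--} \emph{There is a twisting $3$-band.}

Otherwise, the continuous function $\rho_3$ is constant. A $3$-band meeting $F_{(1,1,0)}$ is flexible by Lemma~\ref{lem:sign}, so this constant is irrational by Lemma~\ref{lem:generic}. Then no $3$-band is rigid, and $b^\pm=0$ for all of them. But each facet in the list of the lowest $3$-band meets $F_{e_3}$, so it satisfies $m_3=1$ by Lemma~\ref{lem:full}(2). For this band $b^\pm>0$, a contradiction.

\smallskip
\textbf{Step 2.--} \emph{There are two twisting coordinates which are jointly injective on a non-empty open set.}

Let $B$ be a twisting $3$-band and let $C\subset B$ be a fiber. Assume that, for every $\gamma$, the function $x_3$ is locally constant on $\gamma(C)\cap B$. Then $\gamma(C)\cap C$ is open and closed in $\gamma(C)$, so any two images of $C$ are disjoint or equal. Let $\Omega$ be a closed disk bounded by $C$, with $\lambda(\Omega)\leq1/2$. Two disks on a sphere with disjoint boundaries are disjoint, or are nested, or cover the sphere and overlap on an open set. For two images of $\Omega$, the last two cases are excluded because $\Gamma$ preserves $\lambda$. Since $\lambda(\Omega)>0$, the curve $C$ has only finitely many images. Their union contradicts Proposition~\ref{pro:closed}.

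So there are a segment $L\subset C$ and an element $\gamma$ such that $\gamma(L)\subset B$ and $x_3\circ\gamma$ is not constant on $L$. After shrinking $L$, it is a side of a small triangle in $B\cap\gamma^{-1}(B)$ on which $\gamma$ is affine. On this triangle, $x_3$ and $x_3\circ\gamma$ are independent.

\smallskip
\textbf{Step 3.--} \emph{Conclusion.}

Let $W$ be the union of the open sets on which two twisting coordinates are defined and jointly injective. It is invariant and non-empty, so its complement is finite by Proposition~\ref{pro:closed}. Let $Y$ be the closure of the union of the flexible bands which are not twisting. By Lemma~\ref{lem:generic}, $Y$ is a union of irrational fibers. Its points have infinite orbits, so $Y\subset W$. By compactness, $Y$ is covered by finitely many of the open sets defining $W$; let $N'$ bound the lengths of their coordinates.

Let $N$ be given by Proposition~\ref{pro:escape}. Every segment has a subsegment which is mapped by a word of length at most $N$ into a flexible band, transversally to the fibers. If this band is twisting, we are done. Otherwise the image lies in $Y$, and some twisting coordinate of length at most $N'$ is affine and non-constant on a smaller subsegment of it. So the twisting bands are $(N+N')$-separating.
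\end{proof}

\subsection{Conclusion}
Let $\U_N\subset\F$ be the cone of parameters for which the twisting bands are $N$-separating, and define $\U$ to be the union of the interiors of the $\U_N$. By Propositions~\ref{pro:closed} and~\ref{pro:measures}, the conclusions of Theorem~\ref{thm:main} hold on $\U$. In view of Proposition~\ref{pro:twisting}, it remains to see that a generic point of $\U_N$ is an interior point.

Let $\Phi_k(t)$ be the total length of the part of $(-\infty,t]$ covered by the intervals of the twisting $k$-bands. Let $\Psi_c$ be the piecewise affine map on $S$ whose components are the functions $\Phi_k\circ x_k\circ\gamma$, for $k=1,2,3$ and $|\gamma|\leq N$. Then $c\in\U_N$ if and only if $\Psi_c$ is constant on no segment, that is, if and only if all level sets of $\Psi_c$ are discrete.

Call a set \emph{semilinear} if it is a finite Boolean combination of half-spaces defined by rational linear forms. The cone $\F$ splits into finitely many semilinear sets on each of which the vertices of $P$ are rational linear functions of $c$, the order of their heights is fixed, the lists of the bands are fixed, and each $\Delta_B$ has a constant sign. Together with \eqref{eq:vieta}, this shows that the graph of $(c,x)\mapsto\Psi_c(x)$ is semilinear. The discreteness of the level sets is expressed by the formula
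\[
\forall x\in S\quad\exists r>0\quad\forall y\in S,\qquad 0<\|x-y\|_\infty<r\ \Longrightarrow\ \Psi_c(x)\neq\Psi_c(y).
\]
Linear projections preserve semilinear sets (Fourier--Motzkin elimination), so $\U_N$ is semilinear. A generic point lies on no rational hyperplane, so if it belongs to $\U_N$, it is an interior point. This completes the proof of Theorem~\ref{thm:main}.\qed

\section{Equidistribution and spectral gap: proof of Theorem~\ref{thm:gap}}\label{sec:gap}

In the rest of the paper, $c\in\U$, and the cells are those given by Lemma~\ref{lem:cells} for the family of twisting bands.

\subsection{No concentration near finite orbits}
Near a point $x$, the surface $S$ is a cone over the circle $\Sigma_x$ of tangent half-lines. Every $\gamma\in\Gamma$ is conical near $x$, so it induces a homeomorphism $\Sigma_x\to\Sigma_{\gamma(x)}$. Let $\Gamma_x$ denote the stabilizer of $x$.

\begin{lem}\label{lem:link}
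If the orbit of $x$ is finite, there is no $\Gamma_x$-invariant probability measure on $\Sigma_x$.
\end{lem}

\begin{proof}
Say that a half-line at a point \emph{enters} a $k$-band $B$ if its initial open segment lies in $B$ and $x_k$ is not constant on it. Applying the separation property to short segments issued from $x$, we see that every half-line at $x$ has an image which enters a twisting band. So an invariant measure would give positive mass to the half-lines whose image by $\gamma$ enters $B$, for some $\gamma$ and some twisting $k$-band $B$. Replacing $x$ by $\gamma(x)$, we may assume that $\gamma$ is the identity.

Set $z_0=x_k(x)$. Since the orbit of $x$ is finite, $\rho_k(z_0)=p/q$ is rational. Near $x$ in the closure of $B$, use the piecewise affine coordinates $(z,\theta)$, where $\theta$ is the signed length along the fibers, measured from a piecewise affine section through $x$. By Lemma~\ref{lem:rotation},
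\[
T_k^q(z,\theta)=\big(z,\ \theta+qw^-(z)-p(w^+(z)+w^-(z))\big)=(z,\ \theta+\tau(z-z_0)),
\]
and $\tau\neq0$ because $B$ is twisting. The half-lines entering $B$ form one or two copies of $\R$, parametrized by the slope $\theta/(z-z_0)$. The element $T_k^q\in\Gamma_x$ acts on them by the translation of length $\tau$. So they have mass zero, a contradiction.
\end{proof}

\begin{lem}\label{lem:limit}
Let $(\mu_n)$ be a sequence of probability measures on $S$ such that $\mu_n(\{x\})\to0$ for every $x$, and $\gamma_*\mu_n-\mu_n\to0$ in total variation for every $\gamma\in\Gamma$. Then $\mu_n$ converges weakly to $\lambda$.
\end{lem}

\begin{proof}
Any limit $\mu$ is invariant, so by Proposition~\ref{pro:measures} it suffices to show that $\mu$ has no atom. An atom $x$ has a finite orbit. Let $\widehat S$ be the compact surface obtained by replacing $x$ by the circle $\Sigma_x$; the group $\Gamma_x$ acts on it by homeomorphisms. View the restriction of $\mu_n$ to $S\setminus\{x\}$ as a measure on $\widehat S$. Along a further subsequence, these measures converge to a $\Gamma_x$-invariant measure which projects onto $\mu$. It gives mass $\mu(\{x\})>0$ to $\Sigma_x$, contradicting Lemma~\ref{lem:link}.
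\end{proof}

Assertion (1) of Theorem~\ref{thm:gap} follows, because a point belongs to at most one orbit of the sequence.

\subsection{The spectral gap}
We use microlocal defect measures \cite{Tar,Ger}, in the following form. If $\Omega\subset\R^2$ is open and $(f_n)$ converges weakly to $0$ in $L^2(\Omega)$, then there are a subsequence and a positive measure $\omega$ on $\Omega\times\mathbb P^1(\R)$ such that
\begin{equation}\label{eq:defect}
\int_{\R^2}a([\xi])\,\big|\widehat{\chi f_n}(\xi)\big|^2d\xi\ \longrightarrow\ \int|\chi(x)|^2a([\xi])\,d\omega(x,[\xi])
\end{equation}
for all $\chi\in C_c(\Omega)$ and $a\in C(\mathbb P^1(\R))$.

Suppose that Assertion (2) fails. Then there are unit vectors $f_n$ of mean zero such that $f_n\circ\gamma-f_n\to0$ in $L^2$ for every $\gamma$. Since $\lambda$ is ergodic, $f_n\to0$ weakly. By Lemma~\ref{lem:limit}, $|f_n|^2\lambda\to\lambda$. Applying \eqref{eq:defect} in the interior of each facet, we obtain a measure $\omega$ on the bundle of cotangent lines. Taking $a=1$ shows that it projects onto $\lambda$. On an open set where $\gamma$ is affine, a linear change of variables in \eqref{eq:defect} shows that the derivative of $\gamma$ preserves $\omega$. Such open sets cover $S$ up to a set of area zero, so $\omega$ is $\Gamma$-invariant.

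Let $B$ be a twisting $k$-band, and set $u=\theta/(w^++w^-)\in\R/\Z$, with $\theta$ as above. Outside finitely many segments, $(z,u)$ are smooth coordinates on $B$, and $T_k(z,u)=(z,u+\rho_k(z))$. This map sends the line spanned by $s\,dz+du$ to the line spanned by $(s-\rho_k'(z))\,dz+du$. Since $\rho_k'$ does not vanish, the Poincar\'e recurrence theorem shows that, above $B$, the measure $\omega$ is carried by the line spanned by $dz$.

Now take a cell of dimension $2$, with independent twisting coordinates $\varphi_1,\varphi_2$. By invariance, above this cell $\omega$ is carried both by the line spanned by $d\varphi_1$ and by the line spanned by $d\varphi_2$. So it vanishes there, although it projects onto $\lambda$. This contradiction concludes the proof.\qed

\section{Finitely many finite orbits: proof of Theorem~\ref{thm:finite}}\label{sec:finite}

Theorem~\ref{thm:finite} results from Theorem~\ref{thm:main} and the next two lemmas.

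\begin{lem}\label{lem:commensurable}
If there are infinitely many finite orbits, the numbers $\Delta_B$ attached to the twisting bands are rational multiples of each other.
\end{lem}

\begin{proof}
If $z$ is the height of a rational fiber in a twisting band $B$, then $w^+(z)/w^-(z)$ is rational, and \eqref{eq:delta} gives $w^\pm(z)\in\Q\Delta_B$. One of the integers $b^\pm$ is non-zero. So the length of a rational fiber of $B$, and the difference between the heights of two such fibers, both lie in $\Q\Delta_B$.

Let $\varphi_1,\varphi_2$ be twisting coordinates, attached to bands $B_1,B_2$, and given by maps which are affine on an open subset $V$ of a facet. Suppose that they are independent. By Theorem~\ref{thm:gap}(1), the points with a finite orbit are dense. So, in a fixed small disk of $V$, we can choose such a point $x$ for which the rotation number of the fiber of height $\varphi_1(x)$ has an arbitrarily large denominator $q$. The orbit of $x$ then contains a point $y\in V$ on the same level segment of $\varphi_1$, at a distance $t$ equal to the length of that fiber divided by $q$. Thus $t\in\Q\Delta_{B_1}$. On the other hand $\varphi_2(y)-\varphi_2(x)$ is a non-zero integral multiple of $t$, and it lies in $\Q\Delta_{B_2}$. Hence $\Delta_{B_1}/\Delta_{B_2}\in\Q$.

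Finally, let $B$ and $B'$ be any two twisting bands. Since there are dense orbits, $B$ meets $\gamma^{-1}(B')$ for some $\gamma$. The intersection contains an open subset of a cell of dimension $2$ on which $\gamma$ is affine. There, each of the coordinates attached to $B$ and $B'$ is independent from one of two independent coordinates of the cell. So $\Delta_B/\Delta_{B'}\in\Q$.
\end{proof}

\begin{lem}
If $c\in\F$ is generic, the numbers $\Delta_B$ attached to the twisting bands are not all rational multiples of each other.
\end{lem}

\begin{proof}
Otherwise, by genericity, there is a non-zero rational linear form $\delta$ on $\R^M$ such that, for every band $B$, the linear form $\Delta_B$ lies in $\Q\delta$. We shall prove that $\delta$ involves none of the variables $c_m$. Note that $P$ is simple, because four facets through a point would give a rational linear relation between the $c_m$. Set $m^+=(1,1,1)$, $m^0=(1,1,0)$ and $m^-=(1,1,-1)$.

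\smallskip
\textbf{Step 1.--} \emph{The facets $F_{m^+}$ and $F_{m^0}$ share an edge.}

The vector $(1,1,1/2)$ is a non-negative combination of the three normals at some vertex. By Lemma~\ref{lem:full}(3), these lie in a face of the cube, so the combination is convex. The normals with a positive weight then lie on the edge $[m^-,m^+]$ of the cube. By Lemma~\ref{lem:full}(1), they cannot include both $m^-$ and $m^+$. So they are $m^0$ and $m^+$, and the claim follows since $P$ is simple.

\smallskip
\textbf{Step 2.--} \emph{The jump of $\Delta$ across this edge.}

We take $k=3$. The edge lies at height $z_0=c_{m^0}-c_{m^+}$, with $F_{m^+}$ below it and $F_{m^0}$ above it. The height of a vertex is a rational linear form in the coefficients of its three facets. By genericity, the two ends of our edge are thus the only vertices at height $z_0$. At each of them, the third facet has one edge going down and one edge going up. So, if $B$ and $B'$ are the $3$-bands just below and just above $z_0$, the list of $B'$ is obtained from that of $B$ by replacing $m^+$ by $m^0$.

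By Lemma~\ref{lem:full}(2), the two neighbors of $m^0$ in this list have $m_1=1$ or $m_2=1$. Their normals are therefore different from $(0,-1)$ and $(-1,0)$, so the support number of the normal $(1,1)$ does not occur in $w^-$. It occurs in $w^+$ with coefficient $1$. Hence $w^-$ is given by the same affine function on $B$ and $B'$, while $b^+$ decreases by $1$. Evaluating \eqref{eq:delta} at $z_0$, we get
\[
\Delta_{B'}-\Delta_B=w^-(z_0)=a^-(c)+b^-(c_{m^0}-c_{m^+}).
\]
Since $w^-(z_0)>0$, this linear form is a non-zero multiple of $\delta$.

\smallskip
\textbf{Step 3.--} \emph{Conclusion.}

The form $a^-$ involves none of $c_{m^+}$, $c_{m^0}$, $c_{m^-}$, $c_{e_3}$. So $\delta$ involves neither $c_{m^-}$ nor $c_{e_3}$, and the coefficients of $c_{m^0}$ and $c_{m^+}$ in $\delta$ are opposite. The same argument applies after any symmetry of the cube. The symmetry $m_3\mapsto-m_3$ shows that $\delta$ does not involve $c_{m^+}$, and hence does not involve $c_{m^0}$. Every element of $M$ is the image of $m^+$, $m^0$ or $e_3$ by a symmetry of the cube, so $\delta=0$. This is a contradiction.
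\end{proof}

\section{Rational points: proof of Theorem~\ref{thm:integral}}\label{sec:integral}

Let $c\in\U\cap\Z^M$. The elements of $\Gamma$ are piecewise affine with integral coefficients. They preserve each $S_n$, so rational points have finite orbits. Conversely, suppose that $x$ has a finite orbit. On a twisting band, $\rho_k$ is a non-constant M\"obius function with rational coefficients, so rational fibers have rational heights. Thus the coordinates of the cell containing $x$ take rational values at $x$. They are jointly injective on the affine span of this rational cell, so $x$ is rational.

To bound the number of orbits, we need an elementary fact.

\begin{lem}\label{lem:sieve}
Let $\eta>0$. If $n$ is large enough, then for all integers $\alpha,\beta$, any $\eta\sqrt n$ consecutive integers include an integer $t$ such that $\gcd(\alpha+t\beta,n)=\gcd(\alpha,\beta,n)$.
\end{lem}

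\begin{proof}
Set $g=\gcd(\alpha,\beta,n)$. We want $(\alpha+t\beta)/g$ to be prime to $n/g$. Each prime factor $p$ of $n/g$ excludes at most one class of $t$ modulo $p$. By inclusion--exclusion, among $H$ consecutive integers at least $H\prod_{p\mid n}(1-1/p)-2^{r}$ are admissible, where $r$ is the number of prime factors of $n$. Both $2^r$ and the inverse of the product are $n^{o(1)}$.
\end{proof}

Fix a cell of dimension $2$, with independent twisting coordinates $\varphi_1,\varphi_2$ attached to bands $B_1,B_2$. Identify the plane of the cell with $\R^2$ by an integral affine isomorphism. Then $\varphi=(\varphi_1,\varphi_2)$ is an affine map with integral coefficients, of determinant $D\neq0$. Choose a parallelogram $R=\varphi^{-1}(J_1\times J_2)$ inside the cell, where $J_1,J_2$ are non-trivial compact intervals. We label a point $x\in R\cap S_n$ by $(u_1,u_2)=n\varphi(x)\in\Z^2$, and we set
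\[
K=|D\Delta_{B_1}\Delta_{B_2}|,\qquad K_0=K|D|,\qquad K_1=KK_0.
\]
Note that $\gcd(u_1,u_2,n)$ divides both coordinates of $D\,nx$, as well as $Dn$. Since $x$ has denominator $n$, it divides $D$.

\smallskip
\textbf{Step 1.--} \emph{Without leaving the orbit of $x$, we may change $u_2$ by any multiple of $K\gcd(u_1,n)$, as long as it stays in $nJ_2$. The same holds with the indices exchanged.}

By Lemma~\ref{lem:rotation}, the twist of $B_1$ can move a point of the fiber of height $z=u_1/n$ by any length in the group $\Z w^+(z)+\Z w^-(z)$. This group contains
\[
b^-w^+-b^+w^-=\Delta_{B_1}\qquad\text{and}\qquad a^+w^--a^-w^+=z\Delta_{B_1},
\]
so it contains $\gcd(u_1,n)\Delta_{B_1}/n$. We can therefore move $x$ along the level segment of $\varphi_1$ by any multiple of this length. If $v$ is the primitive direction of this segment, the integer $d\varphi_2(v)$ divides $D$. The claim follows.

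\smallskip
\textbf{Step 2.--} \emph{For large $n$, every orbit in $S_n$ which meets $R$ contains a point of $R$ such that $\gcd(u_1,n)$ or $\gcd(u_2,n)$ divides $K_0$.}

Set $g_i=\gcd(u_i,n)$. The greatest common divisor of $g_1$ and $g_2$ divides $D$, and their least common multiple divides $n$. So $g_1g_2\leq|D|n$, and we may assume that $g_1\leq\sqrt{|D|n}$. The progression $u_2+Kg_1\Z$ has at least $\eta\sqrt n$ terms in $nJ_2$, for some $\eta>0$ independent of $n$. By Lemma~\ref{lem:sieve}, one of them, $u_2'$, satisfies $\gcd(u_2',n)=\gcd(u_2,Kg_1,n)$. This number divides $K\gcd(u_2,g_1)$, and hence $K_0$.

\smallskip
\textbf{Step 3.--} \emph{For large $n$, at most $2KK_1^2$ orbits in $S_n$ meet $R$.}

Consider two points of $R\cap S_n$ with labels $(u_1,u_2)$ and $(u_1',u_2')$, such that $\gcd(u_1,n)$ and $\gcd(u_1',n)$ divide $K_0$. Suppose that $u_2\equiv u_2'$ modulo $K_1$ and $u_1\equiv u_1'$ modulo $KK_1$. By Lemma~\ref{lem:sieve}, there is an integer $u_2''\in nJ_2$, congruent to $u_2$ modulo $K_1$, such that $\gcd(u_2'',n)$ divides $K_1$. Step 1 allows the successive moves
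\[
(u_1,u_2)\longrightarrow(u_1,u_2'')\longrightarrow(u_1',u_2'')\longrightarrow(u_1',u_2').
\]
So at most $KK_1^2$ orbits contain a point of this kind. The same bound holds with the indices exchanged, and we conclude by Step 2.

\smallskip
By Theorem~\ref{thm:gap}(1), all finite orbits but finitely many meet $R$. Since each $S_n$ is finite, the number of orbits in $S_n$ is bounded independently of $n$.\qed

\section{Toric fibers: proof of Corollary~\ref{cor:toric}}\label{sec:toric}

Let $c\in\F$ be generic. As already observed, $P$ is simple. By Lemma~\ref{lem:full}, the three normals at a vertex span a triangle in a face of the cube, and this triangle contains no other integral point. So they form a basis of $\Z^3$, and $P$ is a Delzant polytope.

A \textbf{symmetric probe} is a chord of $P$ with a primitive integral direction $v$, whose two ends lie in the interiors of facets $F_m$ with $\langle m,v\rangle=\pm1$. We use the following theorem of Brendel \cite[Theorem~A]{Bre}, which builds on \cite{ABM}: \emph{if two interior points $x,y$ of a symmetric probe are symmetric about its midpoint, then $L_x$ and $L_y$ are Hamiltonian isotopic.}

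Every chord parallel to some $e_k$ whose ends avoid the edges of $P$ is a symmetric probe. The other chords in these three directions cover a set of volume zero, and $\Gamma$ preserves the volume. So, for almost every $x\in P$, the tori $L_{\gamma(x)}$, $\gamma\in\Gamma$, are all Hamiltonian isotopic.

Let $c-s$ be the parameter with coordinates $c_m-s$. By \eqref{eq:vieta}, it defines the same involutions as $c$, and its tropical Wehler surface is $\{h=s\}$. It belongs to $\F$ for $0<s<s_0$, if $s_0$ is small, and it is generic for all but countably many $s$. For such an $s$, Theorem~\ref{thm:finite} shows that all but finitely many points of $\{h=s\}$ have an orbit which is dense in this sphere. The corollary follows from Fubini's theorem.\qed

\end{document}
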